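# NON-ARCHIMEDEAN PERIOD MAPS AND ALGEBRAICITY

Claude

*Autonomous unpublished manuscript*

**Introduction.**

Let $K$ be a finite extension of $\mathbb{Q}_p$ and let $X$ be a smooth, proper, geometrically connected rigid analytic space over $K$ of dimension $d\geq 1$. Let $\mathbb{L}$ be a de Rham $\mathbb{Z}_p$-local system on $X$. Near each classical point, $\mathbb{L}$ defines a period map from $X$ to a flag variety. Its derivative is the Kodaira-Spencer map $\theta$. In this paper we use $\theta$ to prove that $X$ is algebraic, and to decide when $X$ is locally symmetric.

The question comes from uniformization. The compact quotients of Drinfeld's space are projective [Mu]. Van der Put and Voskuil looked for more symmetric spaces among the flag domains $Y^s\subseteq Y^{ss}$ (See [PV] and [V]). If $Y^s=Y^{ss}$, the quotients are proper, but in general not algebraic. If $Y^s\neq Y^{ss}$, they are not proper, and [V] closes by asking for an analogue of the Baily-Borel compactification. On the other hand, spaces étale over period domains uniformize the basic loci of Shimura varieties [RZ].

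Over $\mathbb{C}$ there is a general reason for algebraicity. Compact quotients of bounded domains are projective [Kod], and a compact manifold with a generically immersive polarized period map is Moishezon [G]. We prove a $p$-adic theorem of this kind. We know of no earlier one for local systems that are not assumed to come from algebraic geometry.

Call a classical point $x$ *basic* if the Galois representation $\mathbb{L}_x$ is potentially crystalline and its isocrystal has a single slope. Suppose that $\theta$ is injective at some point and that one of the following holds:

a) $X$ has at least one basic point.

b) $X$ has good reduction, and $\mathbb{L}$ is crystalline and geometrically semisimple.

*Then $X$ is bimeromorphic to a projective variety of general type. If $\theta$ is injective everywhere, then $X$ is projective and its canonical bundle is ample* (theorem 5.2). No polarization is assumed, and in case (a) nothing is assumed about the reduction of $X$.

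Now let $\mathbb{L}$ be a local system of semisimple Lie algebras whose period map is étale. We prove that *$X$ is a projective variety whose complex points form a quotient of the corresponding Hermitian symmetric domain, if and only if $X$ has a basic point* (theorem 6.3). In higher rank $X$ is then a Shimura variety, up to finite étale covers. This is a converse of Rapoport-Zink uniformization. It characterizes compact Shimura varieties among all proper rigid spaces by conditions at a single prime.

For minuscule cocharacters, a basic period domain such as $Y^{ss}$ carries a universal local system on its admissible locus, and all its classical points are basic. So a smooth compactification of a quotient of this locus, or of a space étale over it, is bimeromorphically algebraic as soon as the local system extends to it with a lattice.

The proof uses Scholze's Hodge-Tate period map ([S.2], [CS]) in place of the Hodge metric. As in [S.2], this map gives the Griffiths line bundle $L$ a semipositive metric. The difficulty is strict positivity. To each point of the monodromy cover of $X$ we attach a compact *null set* $F$. We show that all analytic functions on $F$ are constant, and that $L$ is big if $F$ is small. Near a basic point, $p$-adic Hodge theory forces the de Rham period map to be constant on $F$, so $F$ is small. In case (b) we get the same conclusion on a closed Newton stratum from the theory of weights. The null set is modelled on the decomposition of the core of a complex manifold in [PS]. The local theory of the period maps that we use is developed further in [HK].

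## §1. De Rham local systems and period maps

**1.1.** This section fixes the notation and recalls some $p$-adic Hodge theory. Let $C$ be a completed algebraic closure of $K$. Logarithms have base $p$, so that $\log|C^*|=\mathbb{Q}$. Topological terms refer to Berkovich spaces. The sheaves $\widehat{\mathcal{O}}$, $\mathbb{B}^+_{dR}$ and $\mathbb{B}_{dR}$ are regarded as sheaves on diamonds [S.3]. We fix the period $t$ and omit Tate twists. A *geometric point* has values in a complete algebraically closed field $C'\supseteq C$.

A line bundle $L$ on $X$ is called *big* if the ring $R(X,L):=\bigoplus_{m\geq0}H^0(X,L^m)$ has transcendence degree $d+1$. This can be tested over $C$, so in §§1-4 we freely replace $K$ by a finite extension.

**1.2. The Hodge filtration.** Let $E=D_{dR}(\mathbb{L})$. This is a vector bundle on $X$ with an integrable connection and a filtration $\mathrm{Fil}^jE$. Its formation commutes with tensor operations and with pull-back. A local system on a connected smooth space is de Rham if it is so at one classical point (See [LZ] theorem 3.9).

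The connection induces the map $\theta:T_X\to\mathrm{End}(\mathrm{gr}\,E)$. The operators $\theta(v)$ have degree $-1$ and commute with each other. The *Griffiths bundle* is
$$L:=\bigotimes_j\det\mathrm{Fil}^jE,$$
where $j$ runs through the integers with $0\neq\mathrm{Fil}^jE\neq E$.

**1.3. The Hodge-Tate period map.** Let $X_n\to X_C$ be the smallest connected Galois cover that trivializes $\mathbb{L}/p^n$, and let $\widetilde X=\varprojlim X_n$. On $\widetilde X$ the local system $\mathbb{L}[1/p]$ is a constant vector space $V$. The horizontal sections of $E\otimes\mathcal{O}\mathbb{B}^+_{dR}$ form a lattice $\Xi\subset V\otimes\mathbb{B}_{dR}$ with $\Xi/t\Xi=E\otimes\widehat{\mathcal{O}}$. We need the following facts ([S.1] §7, [CS] §2.2 and §3.4).

Pro-étale locally, $V\otimes\mathbb{B}^+_{dR}$ has a basis $v_i$ such that the $t^{a_i}v_i$ form a basis of $\Xi$. Here the $a_i$ are the jumps of the Hodge filtration. One has
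$$\mathrm{Fil}^jE\otimes\widehat{\mathcal{O}}=\text{the image of }\ \Xi\cap t^j(V\otimes\mathbb{B}^+_{dR})\ \text{ in }\ \Xi/t\Xi.\tag{1}$$

The $v_i$ with $a_i\leq j$ span the $j$-th step of the Hodge-Tate filtration of $V\otimes\widehat{\mathcal{O}}$. Its graded pieces are $\mathrm{gr}^jE\otimes\widehat{\mathcal{O}}$. This filtration defines a map $\pi:\widetilde X\to\mathcal{F}\ell$ to a flag variety of $V_C$. Let $\mathcal{O}(1)$ be the product of the determinants of the universal quotients on $\mathcal{F}\ell$. It is very ample, and $\pi^*\mathcal{O}(1)=L\otimes\widehat{\mathcal{O}}$.

**1.4. Charts.** A *chart* consists of a closed polydisc $U\subset X$, an isocrystal $D$ over the maximal unramified subfield of $K$, and a horizontal trivialization $E|_U=D\otimes\mathcal{O}_U$. Thus $\Xi=D\otimes\mathbb{B}^+_{dR}$ over $U$. We require that at every geometric point $\xi$ of $\widetilde X$ over $U$ this identification comes from a Frobenius-equivariant isomorphism
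$$c_\xi:V\otimes B_{\max}(C')\xrightarrow{\ \sim\ }D\otimes B_{\max}(C').$$
The Hodge filtration gives the period map from $U$ to a flag variety of $D_K$.

Shimizu has proved the following ([Sh] §7 and §9). If $\mathbb{L}_x$ is potentially crystalline, then after a finite extension of $K$ the local system is horizontal crystalline near $x$. So $x$ is the centre of a chart, and $D$ is the isocrystal of $\mathbb{L}_x$.

The *slope operator* of an isocrystal is the endomorphism that acts as multiplication by $\lambda$ on the part of slope $\lambda$.

## §2. Semipositive metrics and null sets

**2.1.** In this section $\widetilde X=\varprojlim X_n$ may be any tower of connected finite étale covers of $X_C$, and $L$ may be any line bundle on $X_C$. The space $\widetilde X$ is compact and Hausdorff. We define the null set of a point and prove its two main properties, propositions 2.7 and 2.8.

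An open or closed subset $S\subseteq\widetilde X$ defines a subdiamond, which consists of the points whose maximal generalization lies in $S$. We write $\widehat{\mathcal{O}}(S)$ and $\mathbb{B}^+_{dR}(S)$ for the sections over it. A function has *finite level* if it is the pull-back of an analytic function on an open subset of some $X_n$.

**2.2. Definition.** A real function on an open subset of $\widetilde X$ is called *psh* if locally it has the form $\frac1N\log\max_j|g_j|$. Here the $g_j$ are finitely many functions of finite level without common zero. Sums and maxima of psh functions are psh, and so are rational constants.

A metric on the pull-back of $L$ to $\widetilde X$ is called *semipositive* if $-\log\|e\|$ is psh for every local frame $e$ of $L$.

**2.3. Lemma.**

i) *Let $f\in\widehat{\mathcal{O}}(S)$, $\xi\in S$ and $\eta>0$. There is a function $g$ of finite level, defined near $\xi$, such that $|f-g|<\eta$ on a neighbourhood of $\xi$ in $S$.*

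ii) *If sections $s_0,\dots,s_r$ generate $L\otimes\widehat{\mathcal{O}}$ on $\widetilde X$, then the metric $\|e\|:=(\max_j|s_j/e|)^{-1}$ is semipositive.*

*Proof.* Let $H$ be the union of the completed residue fields of the images of $\xi$ in the spaces $X_n$. The value $f(\xi)$ lies in a completed algebraic closure of $H$ and is Galois invariant. By the theorem of Ax [Ax], it lies in the completion of $H$. The germs of finite level have dense image in $H$. So there is a $g$ with $|f-g|(\xi)<\eta$. Since $|f-g|$ is continuous, this proves (i).

For (ii), use (i) to approximate each $s_j/e$ locally by a function $g_j$ with an error less than $\max_j|s_j/e|$. Then $\max_j|s_j/e|=\max_j|g_j|$.

The next lemma is known (See [GM]). We give the proof, because we will use the construction.

**2.4. Lemma.** *Let $L$ have a semipositive metric. Then some $X_n$ has a proper flat formal model $\mathfrak{X}_n$ with reduced special fibre $\overline X_n$, such that for some $N\geq1$ the sections of $L^N$ of norm $\leq1$ form a line bundle $\mathcal{L}$ on $\mathfrak{X}_n$. Its reduction $\overline{\mathcal{L}}$ is nef.*

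*Proof.* By compactness there are $n$, $N$ and finitely many affinoid domains $B_i\subset X_n$, whose interiors cover $X_n$, such that the metric of $L^N$ is given on $B_i$ by generating sections $s_{ij}$ as in 2.3(ii). Choose compact strictly analytic domains $B_i'$ with $B_i\cup B_i'=X_n$ and $\bigcap_iB'_i=\emptyset$.

By Raynaud's theory and the reduced fibre theorem [BLR], there is a model with reduced special fibre in which all $B_i$ and $B_i'$ come from open formal subschemes, and in which the maps $(s_{ij})_j$ from $B_i$ to projective space extend. The model is proper, since $X_n$ is proper. Over $B_i$ the sheaf $\mathcal{L}$ is the pull-back of $\mathcal{O}(1)$, so it is invertible.

Let $\Gamma\subseteq\overline X_n$ be irreducible and closed. Its generic point lies outside some open set $\overline{B'_i}$. Hence $\Gamma\subseteq\overline B_i$, and $\overline{\mathcal{L}}|_\Gamma$ is generated by global sections. So $\overline{\mathcal{L}}$ is nef.

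**2.5. Definition.** Fix a semipositive metric on $L$ and a point $\tilde x\in\widetilde X(C)$ with image $x\in X_C$. Let $\mathcal{P}$ be the set of functions $\phi:\widetilde X\to\mathbb{R}_{\geq0}$ with $\phi(\tilde x)=0$, for which there is an integer $m\geq1$ such that $\phi-m\log\|e\|$ is psh for all local frames $e$. Any larger $m$ will then also do. The *null set* of $\tilde x$ is
$$F:=\{\xi\in\widetilde X\mid\phi(\xi)=0\text{ for all }\phi\in\mathcal{P}\}.$$

The set $\mathcal{P}$ is closed under addition. By compactness, every neighbourhood of $F$ therefore contains a set $\{\phi\leq2\}$ with $\phi\in\mathcal{P}$.

**2.6. Lemma.** *Let $\phi\in\mathcal{P}$. Let $u\geq0$ be a psh function on an open set containing $\{\phi\leq2\}$, with $u(\tilde x)=0$. Then there is a $\psi\in\mathcal{P}$ that equals $u$ on $\{\phi\leq1\}$. In particular, $u$ vanishes on $F$.*

*Proof.* Take an integer $A$ larger than the maximum of $u$ on $\{\phi\leq2\}$. Put $\psi:=\max(u,A(\phi-1))$ on $\{\phi\leq2\}$ and $\psi:=A(\phi-1)$ elsewhere. Near the points where $\phi=2$ the two formulas agree. If $m$ works for $\phi$, then both $u-Am\log\|e\|$ and $A(\phi-1)-Am\log\|e\|$ are psh. Hence $\psi\in\mathcal{P}$.

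**2.7. Proposition.** *One has $\widehat{\mathcal{O}}(F)=C$ and $\mathbb{B}^+_{dR}(F)=B^+_{dR}(C)$. In particular, $F$ is connected.*

*Proof.* Let $f\in\widehat{\mathcal{O}}(F)$ with $f(\tilde x)=0$, and let $\eta\in|C^*|$. By lemma 2.3 there are finitely many compact sets $N_i\subset\widetilde X$, whose interiors cover $F$, and functions $g_i$ of finite level defined near $N_i$, such that $|f-g_i|<\eta$ on $F\cap N_i$.

The sets $\{\xi\in N_i\cap N_j\mid |g_i-g_j|(\xi)\geq\eta\}$ are compact and do not meet $F$. Remove them from the union of the interiors of the $N_i$. On the remaining open neighbourhood of $F$, the functions $\log\max(1,|g_i|/\eta)$ glue to a psh function $u\geq0$ with $u(\tilde x)=0$. By lemma 2.6, $u$ vanishes on $F$. So $|f|\leq\eta$ on $F$. Since $\eta$ is arbitrary, $f=0$.

It follows that a section of $\mathbb{B}^+_{dR}$ over $F$ that vanishes at $\tilde x$ is divisible by $t$. The quotient again vanishes at $\tilde x$. So the section is divisible by every power of $t$, and hence is zero.

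**2.8. Proposition.** *Suppose that the image of $F$ in $X_C$ is contained in an open polydisc $U$ with centre $x$. Then $L$ is big.*

*Proof.* Let $z_1,\dots,z_d$ be the coordinates on $U$. Choose $\phi\in\mathcal{P}$ such that $\{\phi\leq2\}$ lies over $U$. Choose $n$ such that $\phi$ and the metric are defined by functions of level $n$.

Let $B\subset X_n$ be a small neighbourhood of the image of $\tilde x$ that maps isomorphically onto a closed polydisc around $x$. We may assume that $\phi<1$ on $B$. A psh function is constant near a $C$-point, so we may also assume that $L|_B$ has a frame $e$ of norm $1$.

Take $c\in C^*$ with $|c|$ smaller than the radius of $B$, and apply lemma 2.6 to $u=\log\max(1,|z_1/c|,\dots,|z_d/c|)$. For large $m$, the metric $\|\cdot\|^mp^{-\psi}$ on $L^m$ is semipositive and has level $n$. On $B$ it is given by the sections $e^m$ and $(z_i/c)e^m$.

Let $\zeta\in B$ be the Gauss point of radius $|c|$. It is an interior point of $B$. We apply the construction of 2.4 to the new metric, with $B_1=B$ and $\zeta\notin B_1'$. We may assume that $(c:z_1:\dots:z_d)$ extends to the model. Then $\overline{\mathcal{L}}|_{\overline B}$ is the pull-back of an ample bundle under the resulting map $\overline B\to\mathbb{P}^d$.

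The reduction of $\zeta$ lies over the generic point of $\mathbb{P}^d$. So it is the generic point of an irreducible component $\Gamma$ of $\overline X_n$, and $\Gamma\subseteq\overline B$. Thus $(\overline{\mathcal{L}}|_\Gamma)^d>0$. As $\overline{\mathcal{L}}$ is nef on all components, we get $\overline{\mathcal{L}}^{\,d}>0$.

For a nef line bundle on a proper scheme of dimension $d$, one has by [Kol] VI.2.15:
$$h^0(\overline X_n,\overline{\mathcal{L}}^{\,k})-h^1(\overline X_n,\overline{\mathcal{L}}^{\,k})=\overline{\mathcal{L}}^{\,d}\cdot k^d/d!+O(k^{d-1}).$$
The complex $R\Gamma(\mathfrak{X}_n,\mathcal{L}^k)$ is perfect over $\mathcal{O}_C$. Hence the rank of the free module $H^0(\mathfrak{X}_n,\mathcal{L}^k)$ is at least this number. Its reduction embeds into $H^0(\overline X_n,\overline{\mathcal{L}}^{\,k})$.

So on some component of $\overline X_n$ the reductions of sections form a graded linear series that has dimension $\geq\varepsilon k^d$ in infinitely many degrees $k$, for some $\varepsilon>0$. Such a series contains $d+1$ algebraically independent homogeneous elements ([KK] §3). Their lifts are algebraically independent in $R(X_n,L)$. Finally, $R(X_n,L)$ is integral over $R(X_C,L)$. This proves the proposition.

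## §3. Basic points

**3.1.** We return to the notation of §1 and prove that the Griffiths bundle is big in case (a). We give $L$ the semipositive metric defined by the pull-backs under $\pi$ of a basis $s_0,\dots,s_r$ of $H^0(\mathcal{F}\ell,\mathcal{O}(1))$. For a given point $\tilde x$ we choose the basis such that $s_1,\dots,s_r$ vanish at $\pi(\tilde x)$. Let $F$ be the null set of $\tilde x$ and let $\Xi_0$ be the fibre of $\Xi$ at $\tilde x$.

**3.2. Proposition.** *The lattice $\Xi$ is constant on $F$, that is, $\Xi|_F=\Xi_0\otimes\mathbb{B}^+_{dR}$.*

*Proof.* Let $\eta\in|C^*|$ with $\eta\leq1$. By lemma 2.3(ii), the function $\log\max(\|s_0\|,\|s_1\|/\eta,\dots,\|s_r\|/\eta)$ belongs to $\mathcal{P}$. Letting $\eta$ tend to $0$, we see that $s_1,\dots,s_r$ vanish on $F$. So $\pi$ is constant on $F$.

We write matrices in a basis $v_i$ of $V\otimes B^+_{dR}(C)$ such that the $t^{a_i}v_i$ span $\Xi_0$. An element $s\in GL(V\otimes\mathbb{B}^+_{dR})$ stabilizes $\Xi_0$ if and only if $t^{a_i-a_j}$ divides $s_{ij}$ whenever $a_i>a_j$. Pro-étale locally on $F$ we have $\Xi=g\,\Xi_0$ with $g\in GL(V\otimes\mathbb{B}^+_{dR})$. We show by induction on $k\geq0$ that $g$ can be chosen with $g\equiv1\bmod t^k$.

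Assume this for $k$. We claim that
$$g_{ij}\equiv0\bmod t^{k+1}\quad\text{whenever }a_i-a_j>k.\tag{2}$$
For $k=0$ this says that $\pi$ is constant. Let $k\geq1$. Any other choice of $g$ has the form $gs$, where $s\equiv1\bmod t^k$ stabilizes $\Xi_0$. Then $(gs)_{ij}\equiv g_{ij}+s_{ij}\equiv g_{ij}\bmod t^{k+1}$ for $a_i-a_j>k$. So the reductions of $t^{-k}g_{ij}$ modulo $t$ glue to an element of $\widehat{\mathcal{O}}(F)$. It vanishes at $\tilde x$, where one can take $g=1$. By proposition 2.7 it is zero. This proves (2).

Let $s$ be obtained from $g$ by replacing the entries in (2) by $0$. Then $s$ stabilizes $\Xi_0$ and $gs^{-1}\equiv1\bmod t^{k+1}$. This completes the induction. For $k\geq\max(a_i-a_j)$ the matrix $g$ itself stabilizes $\Xi_0$.

**3.3. Proposition.** *Let $(U,D)$ be a chart with centre $x$, and assume that $\theta$ is injective at $x$. Let $F$ be the null set of a point $\tilde x$ over $x$. Suppose that on an open subset $T\subseteq X$ containing the image of $F$ there is a horizontal endomorphism $\nu$ of $E$, whose value at $x$ is the slope operator of $D$. Then $L$ is big.*

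*Proof.* We shrink $U$ so that it lies in $T$ and the period map is an immersion on $U$. Then $\nu|_U$ is the slope operator of $D$. Being horizontal, $\nu$ acts on $\Xi$ over $T$. By propositions 3.2 and 2.7, its restriction to $F$ is a constant endomorphism of $\Xi_0$.

Let $\xi$ be a geometric point of $F$ over $U$, with field $C'$. Consider the automorphism
$$\gamma:=c_\xi\circ c_{\tilde x}^{-1}$$
of $D\otimes B_{\max}(C')$. It commutes with the Frobenius $\varphi$. It preserves $D\otimes B^+_{dR}(C')$, because $\Xi$ is constant on $F$. It commutes with the slope operator, because $\nu$ is constant on $F$.

The last property means that $\gamma$ lies in $\mathrm{End}(D)_0\otimes B_{\max}(C')$, where $\mathrm{End}(D)_0$ is the part of slope zero. Let $J$ be the $\mathbb{Q}_p$-algebra of endomorphisms of the isocrystal $D\otimes\breve{\mathbb{Q}}_p$. Then $\mathrm{End}(D)_0\otimes\breve{\mathbb{Q}}_p=J\otimes\breve{\mathbb{Q}}_p$. By the fundamental exact sequence,
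$$\gamma\in J\otimes_{\mathbb{Q}_p}\big(B_{\max}(C')^{\varphi=1}\cap B^+_{dR}(C')\big)=J.$$

By (1), the Hodge filtration at $\xi$ is the image under $\gamma$ of the Hodge filtration at $x$. It is therefore defined over $C$. Since the period map is an immersion, the image of $\xi$ in $U_C$ is a $C$-point.

Let $z_1,\dots,z_d$ be the coordinates on $U$. We have shown that on the part of $F$ over $U$ the function $\rho=\max_i|z_i|$ takes values in $|C|$. Choose a small $r>0$ that is not in $|C|$. Then $F\cap\{\rho<r\}=F\cap\{\rho\leq r\}$ is open and closed in $F$. Since $F$ is connected, it lies over the open polydisc of radius $r$. Now apply proposition 2.8.

**3.4. Theorem.** *If $X$ has a basic point and $\theta$ is injective at some point, then $L$ is big.*

*Proof.* By 1.4 there is a chart $(U,D)$ such that $D$ has a single slope $\lambda$. The map $\theta$ is injective on a dense Zariski open subset of $X$. So after shrinking $U$ we may assume that $\theta$ is injective at its centre. Apply proposition 3.3 with $T=X$ and $\nu=\lambda\cdot\mathrm{id}$.

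## §4. Good reduction

**4.1.** In this section $X$ is the generic fibre of a smooth proper formal scheme over $\mathcal{O}_K$, with special fibre $X_0$ and specialization map $sp$. We assume that $\mathbb{L}$ is *crystalline*, that is, associated with a convergent $F$-isocrystal $\mathcal{E}$ on $X_0$ (See [GR] §2). We construct the endomorphism $\nu$ of proposition 3.3 on the tube of a closed Newton stratum.

**4.2. Facts on $F$-isocrystals.** The bundle $E$ with its connection is the realization of $\mathcal{E}$. At a classical point $x$, the isocrystal of $\mathbb{L}_x$ is the fibre of $\mathcal{E}$ at $sp(x)$.

Let $\xi$ be a geometric point of $\widetilde X$. The lattice $\Xi_\xi$ defines a modification of the trivial bundle $V\otimes\mathcal{O}$ on the Fargues-Fontaine curve. This modification is the bundle of the $\varphi$-module obtained by evaluating $\mathcal{E}$ on $A_{cris}(\mathcal{O}_{C'})$. The slopes of such a module can be read off over the residue field ([FF] Ch. 11). Hence $\Xi_\xi$ determines the Newton polygon of $\mathcal{E}$ at $sp(\xi)$.

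On a smooth proper variety over a finite field one also has the following.

i) The radical of the monodromy group of the isocrystal underlying an $F$-isocrystal is unipotent ([DA] §3). So all characters of this group have finite order.

ii) Fix an isomorphism $\iota:\overline{\mathbb{Q}}_p\to\mathbb{C}$. An irreducible $F$-isocrystal with coefficients in $\overline{\mathbb{Q}}_p$ is $\iota$-pure ([A], [Ke.2]). An $\iota$-pure $F$-isocrystal is *geometrically semisimple*, that is, its underlying isocrystal is semisimple ([AC] §4.3, [DA] §3).

A geometrically semisimple $F$-isocrystal has the same underlying isocrystal as its semisimplification, and purity is preserved by pull-back. So by (ii), geometric semisimplicity is preserved by pull-back along any morphism of smooth proper varieties.

**4.3. Proposition.** *If $V$ is a semisimple representation of $\pi_1(X_C)$, then $\mathcal{E}$ is geometrically semisimple.*

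*Proof.* Fix a point $x\in X(K)$. Let $G\subseteq GL(V)$ be the Zariski closure of the image of $\pi_1(X_C)$. Let $H\subseteq GL(E_x)$ be the monodromy group of the isocrystal underlying $\mathcal{E}$. Identify $V\otimes B_{dR}$ with $E_x\otimes B_{dR}$.

We apply the de Rham comparison theorem ([S.1] theorem 8.4) in degree $0$ to all tensor constructions of $\mathbb{L}$. It shows that over $B_{dR}$ the groups $G$ and $H$ have the same invariant tensors.

The group $G$ is reductive, so it is the stabilizer of its invariant tensors. The same is true for $H$. Indeed, by Chevalley's theorem $H$ is the stabilizer of the line through some tensor $w$. By 4.2(i) it fixes a power $w^{\otimes N}$, and so it is the stabilizer of $w^{\otimes N}$. Hence $G$ and $H$ agree over $B_{dR}$, and $H$ is reductive.

**4.4. Proposition.** *Let $\mathcal{E}$ be geometrically semisimple, and let $Z\subseteq X_0$ be a reduced closed subscheme on which the Newton polygon is constant. Then $\mathcal{E}|_Z$ has an endomorphism $\nu$ whose fibre at every closed point is the slope operator.*

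*Proof.* By de Jong's theorem there is a proper surjective map $Z'\to Z$ with $Z'$ smooth and projective. The pull-back $\mathcal{E}'$ of $\mathcal{E}$ to $Z'$ is geometrically semisimple, and it has a slope filtration ([Ke.1] §4).

Let $\mathcal{E}_1$ be the first step of this filtration and let $\mathcal{Q}=\mathcal{E}'/\mathcal{E}_1$. The horizontal sections of the projection $\mathcal{E}'\to\mathcal{Q}$ form a non-empty torsor under the space of horizontal maps $\mathcal{Q}\to\mathcal{E}_1$. This space has finite dimension and no part of slope zero. So $\varphi-1$ is bijective on it, and there is a $\varphi$-invariant section. By induction $\mathcal{E}'$ is a direct sum of $F$-isocrystals with a single slope. This defines $\nu$ on $Z'$.

The two pull-backs of $\nu$ to $Z'\times_ZZ'$ agree at all closed points, and hence they agree. Therefore $\nu$ descends to $Z$ ([O] theorem 4.6).

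**4.5. Theorem.** *Let $X$ have good reduction, and let $\mathbb{L}$ be crystalline and geometrically semisimple. If $\theta$ is injective at some point, then $L$ is big.*

*Proof.* Choose a Newton polygon that is maximal among those occurring on $X_0$. Its stratum $Z$ is closed, by Grothendieck's specialization theorem. The tube $T=sp^{-1}(Z)$ is open and non-empty. So it contains a classical point $x$ at which $\theta$ is injective, and $x$ is the centre of a chart.

Let $F$ be the null set of a point over $x$. By proposition 3.2 and 4.2, the image of $F$ lies in $T$. Propositions 4.3 and 4.4 give an endomorphism $\nu$ of $\mathcal{E}|_Z$. Its realization is a horizontal endomorphism of $E|_T$. Now apply proposition 3.3.

## §5. Algebraicity

**5.1.** We deduce the main theorem from the bigness of $L$. The passage from $L$ to the canonical bundle $K_X$ follows the method of Viehweg and Zuo [VZ]. Lemma 5.3 replaces the curvature estimate that this method requires.

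**5.2. Theorem.** *Let $X$ be a smooth, proper, geometrically connected rigid analytic space over $K$. Let $\mathbb{L}$ be a de Rham $\mathbb{Z}_p$-local system on $X$ whose Kodaira-Spencer map $\theta$ is injective at some point. Assume one of the following:*

a) *$X$ has a basic point.*

b) *$X$ has good reduction, and $\mathbb{L}$ is crystalline and geometrically semisimple.*

*Then $X$ is bimeromorphic to a smooth projective variety of general type. If $\theta$ is injective at every point, then $X$ is projective and $K_X$ is ample.*

The proof is given in 5.5, after two lemmas.

**5.3. Lemma.** *Let $Y$ be a smooth projective variety over $K$ with a de Rham $\mathbb{Z}_p$-local system, and let $E$ be its filtered bundle. Let $M$ be a line bundle with a non-zero map $M\to\mathrm{gr}^jE$ whose image is killed by $\theta$. Then $M^{-1}$ is pseudo-effective. If $M$ is a subbundle, then $M^{-1}$ is nef.*

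*Proof.* First let $M$ be a subbundle. The sheaf $\mathcal{O}\mathbb{C}=\mathrm{gr}^0\mathcal{O}\mathbb{B}_{dR}$ is locally a polynomial algebra over $\widehat{\mathcal{O}}$. It has a Higgs field with kernel $\widehat{\mathcal{O}}$ ([S.1] §6). The comparison isomorphism gives $V\otimes\mathcal{O}\mathbb{C}\cong\mathrm{gr}\,E\otimes\mathcal{O}\mathbb{C}$ on $\widetilde Y$, compatibly with the Higgs fields. Therefore $M\otimes\widehat{\mathcal{O}}$ is a subbundle of $V\otimes\widehat{\mathcal{O}}$.

By lemmas 2.3 and 2.4, a power of $M^{-1}$ has a formal model with nef reduction on a finite étale cover of $Y_C$. Degrees on curves are preserved under reduction, so $M^{-1}$ is nef.

In general there is a blow-up of $Y$ on which the saturation $M'$ of $M$ is a subbundle. There $M^{-1}$ is the product of the nef bundle $M'^{-1}$ and an effective one.

**5.4. Lemma.** *Suppose that $L$ is big. Then there are a smooth projective variety $Y$, a smooth proper rigid space $W$, bimeromorphic morphisms $a:W\to X$ and $b:W\to Y$, and a de Rham local system $\mathbb{L}_Y$ on $Y$ with $b^*\mathbb{L}_Y=a^*\mathbb{L}$. One may replace $Y$ by any smooth projective variety that dominates it birationally.*

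*Proof.* Choose $d+1$ algebraically independent sections of a power of $L$. Let $X'$ be the normalized blow-up of their base ideal. The map $X'\to\mathbb{P}^d$ is surjective and generically finite. Its Stein factorization $Y'$ is projective by GAGA, and $X'\to Y'$ is bimeromorphic. Let $Y$ be any projective resolution of $Y'$. Let $W$ be a resolution [Te] of the main component of $X'\times_{Y'}Y$.

The map $b$ is an isomorphism outside a subset of codimension $\geq2$ in $Y$. Let $W_1\to W$ be finite étale. The Stein factorization $Y_1$ of $W_1\to Y$ is normal, and it is étale over $Y$ by purity of the branch locus. The covers $W_1$ and $W\times_YY_1$ agree on a dense Zariski open subset, so they agree. Hence $a^*\mathbb{L}$ descends to $Y$. The descended local system is de Rham by 1.2.

**5.5. Proof of theorem 5.2.** By theorems 3.4 and 4.5, the bundle $L$ is big. Take $Y$ and $W$ as in lemma 5.4. Let $E_Y$ and $L_Y$ be the filtered bundle and the Griffiths bundle of $\mathbb{L}_Y$. Since $b^*L_Y=a^*L$, the bundle $L_Y$ is big.

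Let $r_j$ be the rank of $\mathrm{Fil}^jE$ and put $E':=\bigotimes_j\wedge^{r_j}E_Y$, with $j$ as in 1.2. Then $L_Y$ is the top graded piece of $E'$. Let $k\geq0$ be maximal such that
$$\theta^k:L_Y\otimes T_Y^{\otimes k}\longrightarrow\mathrm{gr}\,E'$$
is non-zero, and let $r$ be its generic rank. Its image is killed by $\theta$. Let $M\subset\mathrm{gr}(\wedge^rE')$ be the saturation of the image of $\wedge^r\theta^k$. It is a line bundle, and $M^{-1}$ is pseudo-effective by lemma 5.3.

So the big line bundle $L_Y^r\otimes M^{-1}$ embeds into $(\Omega^1_Y)^{\otimes kr}$. This forces $k>0$. By the theorem of Campana and Păun ([CP] theorem 7.11), a smooth projective variety is of general type if a tensor power of its cotangent bundle contains a big line bundle. This proves the first statement.

Now assume that $\theta$ is injective everywhere. Then $\wedge^d\theta$ makes $K_X^{-1}$ a subbundle of $\mathrm{gr}(\wedge^d\mathrm{End}\,E)$. It is killed by the Higgs field, since the $\theta(v)$ commute. Choose $Y$ such that the saturation $N$ of the image of $\wedge^dT_Y$ in $\mathrm{gr}(\wedge^d\mathrm{End}\,E_Y)$ is a subbundle. Then $b^*N^{-1}=a^*K_X$, and $N^{-1}$ is nef by lemma 5.3. Moreover,
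$$R(Y,N^{-1})=R(X,K_X)=R(W,K_W)=R(Y,K_Y).$$
This ring is finitely generated [BCHM]. A nef and big line bundle with a finitely generated section ring is semiample ([La] theorem 2.3.15). So $N^{-1}$ and $K_X$ are semiample. They define morphisms from $Y$ and from $X$ to the canonical model $Y^{can}$, which agree on $W$. Let $\Phi:X\to Y^{can}$ be the second one.

The variety $Y^{can}$ has canonical singularities, so $\pi_1(Y)=\pi_1(Y^{can})$ by [Ta]. Thus $\mathbb{L}_Y$ is a pull-back from $Y^{can}$. Since $a$ has connected fibres, $\mathbb{L}$ is a pull-back under $\Phi$. Therefore $\theta$ vanishes on the tangent vectors to the smooth locus of every reduced fibre of $\Phi$ over a classical point. So these fibres are finite, and $\Phi$ is finite. By GAGA, $X$ is projective and $K_X$ is ample.

**5.16. Examples.** *(Numbered apart from the proof; they are not used in it.)*

i) Some hypothesis such as (a) or (b) is needed. Let $X$ be an abeloid variety. The $p$-power division points of a variable point of $X$ define an extension $\mathbb{L}$ of $\mathbb{Z}_p$ by the Tate module of $X$. It is de Rham, and its period map is the logarithm, so $\theta$ is injective. But $X$ is not of general type and need not be algebraic, even if it has good reduction.

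ii) The lattice is needed. The Lubin-Tate $\mathbb{Q}_p$-local system on $\mathbb{P}^d$ has an étale period map, and all classical points are basic.

We do not know whether semisimplicity alone suffices when $X$ has bad reduction and no basic point.

## §6. Uniformization

**6.1.** We now consider spaces whose period map is étale, and determine which of them are locally symmetric.

**6.2. Definition.** We call $\mathbb{L}$ *uniformizing* if the following conditions hold:

i) $\mathbb{L}[1/p]$ is a local system of semisimple Lie algebras.

ii) $\mathrm{gr}^jE=0$ for $|j|>1$.

iii) $\theta$ is an isomorphism $T_X\to\mathrm{gr}^{-1}E$.

Condition (iii) makes sense, since $\mathrm{gr}\,E$ is a bundle of graded semisimple Lie algebras and $\theta(v)$ is a derivation of degree $-1$. The adjoint local system on a compact Shimura variety of neat level is uniformizing, by [DLLZ] theorem 1.2.

The grading is given by a minuscule cocharacter $\mu$ of the adjoint group of $V$. The map $\pi$ takes values in the corresponding variety $\mathcal{F}\ell_\mu\subseteq\mathcal{F}\ell$ of parabolic subalgebras, which has dimension $d$. Let $\mathcal{D}$ be the Hermitian symmetric domain whose compact dual has the type of $\mathcal{F}\ell_\mu$.

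**6.3. Theorem.** *Let $X$ be a smooth, proper, geometrically connected rigid analytic space over $K$ with a uniformizing local system. Then the following are equivalent:*

i) *$X$ has a basic point.*

ii) *$X$ is projective and $K_X$ is ample.*

iii) *$X$ is projective, and for every embedding $K\to\mathbb{C}$ the universal cover of $X(\mathbb{C})$ is $\mathcal{D}$.*

iv) *The map $\pi:\widetilde X\to\mathcal{F}\ell_\mu$ is surjective.*

*They hold if $X$ has good reduction and $\mathbb{L}$ is crystalline and geometrically semisimple.*

*Proof.* Theorem 5.2 gives (i) $\Rightarrow$ (ii) and the last statement. The implication (iii) $\Rightarrow$ (ii) is in [Kod].

We prove (ii) $\Rightarrow$ (iii), using Simpson's uniformization theorem ([Si] §9; compare also [Pa]). The bundle $E$ is algebraic by GAGA, and we work over $\mathbb{C}$. After a finite étale cover, $E$ is a direct sum of flat filtered bundles of simple Lie algebras, and their graded bundles have connected structure groups. Let $\mathfrak{h}=\mathfrak{h}^{-1}\oplus\mathfrak{h}^0\oplus\mathfrak{h}^1$ be one of these graded bundles, with $\mathfrak{h}^{-1}\neq0$. Its rational Chern classes vanish, and $T_X$ is the direct sum of the bundles $\mathfrak{h}^{-1}$. By Simpson's theorem, the universal cover is $\mathcal{D}$ provided that each $\mathfrak{h}$ is stable as a system of Hodge bundles.

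The Kähler-Einstein metric makes $T_X$ polystable with respect to $K_X$, of some slope $-\sigma<0$. So $\mathfrak{h}^{-1}$ and its dual $\mathfrak{h}^1$ are semistable of slopes $-\sigma$ and $\sigma$. The bundle $\mathfrak{h}^0\subseteq\mathrm{End}(\mathfrak{h}^{-1})$ has degree $0$, so it is semistable too. Let $\mathcal{W}\subset\mathfrak{h}$ be a non-zero proper saturated graded subsheaf that is stable under $\mathrm{ad}\,\mathfrak{h}^{-1}$. Then
$$\deg\mathcal{W}\leq\sigma\cdot(\mathrm{rk}\,\mathcal{W}^1-\mathrm{rk}\,\mathcal{W}^{-1}).$$
If $\mathcal{W}^1=0$, then $\mathcal{W}^{-1}\neq0$, since $\mathfrak{h}^0$ acts faithfully on $\mathfrak{h}^{-1}$. So $\deg\mathcal{W}<0$.

Let $\mathcal{W}^1\neq0$. In a fibre, consider the pairs $([z],[w])\in\mathbb{P}(\mathfrak{h}^1)^2$ such that $z$ is orthogonal to $[u,[v,w]]$ for the Killing form, for all $u,v\in\mathfrak{h}^{-1}$. They form a closed set that is stable under the Levi group. If it were non-empty, it would contain a point fixed by a Borel subgroup. Then $z$ and $w$ would be highest root vectors, and taking for $u=v$ a lowest root vector gives a contradiction. Hence $\mathcal{W}^{-1}=\mathfrak{h}^{-1}$. Also $\mathcal{W}^1\neq\mathfrak{h}^1$, because $[\mathfrak{h}^{-1},\mathfrak{h}^1]=\mathfrak{h}^0$ and $\mathcal{W}\neq\mathfrak{h}$. So again $\deg\mathcal{W}<0$. This proves (iii).

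Next we prove (ii) $\Rightarrow$ (iv). The Killing form gives $\mathrm{gr}^1E\cong\Omega^1_X$ and $L^2\cong K_X^4$. So $L$ is ample. Suppose that the compact set $\pi(\widetilde X)$ has a non-empty complement $\Omega$, and pick $y\in\Omega(C)$.

Choose $d$ sections of $\mathcal{O}(1)$ on $\mathcal{F}\ell_\mu$ with finitely many common zeros. A general big cell contains these zeros and $y$, and a one-parameter subgroup contracts this cell to $y$. After translating the sections, we may therefore assume that their common zeros lie in $\Omega$. Then their pull-backs generate $L\otimes\widehat{\mathcal{O}}$.

Apply lemmas 2.3 and 2.4 to these $d$ sections, with $N=1$. Their local approximations differ by sections of norm $<1$. So the reductions glue to $d$ sections that generate $\overline{\mathcal{L}}$. Thus $\overline{\mathcal{L}}$ is a pull-back from $\mathbb{P}^{d-1}$ and $\overline{\mathcal{L}}^{\,d}=0$. But this number equals the degree of $L$ on $X_n$, which is positive. This proves (iv).

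Finally we prove (iv) $\Rightarrow$ (i). Since $\mu$ is minuscule, each point of $\mathcal{F}\ell_\mu$ determines a lattice, and $\pi(\xi)$ determines $\Xi_\xi$. The points for which the resulting modification of $V\otimes\mathcal{O}$ on the Fargues-Fontaine curve is semistable form a non-empty open subset ([CS] §§3.4-3.5). Its preimage in $\widetilde X$ is open and non-empty. So it contains a point over a classical point $x$. At this point the modification is the bundle of the isocrystal underlying $D_{pst}(\mathbb{L}_x)$ ([FF] Ch. 10). Hence this isocrystal has a single slope. The monodromy operator lowers slopes, so it vanishes. Therefore $x$ is basic.

**6.4. Corollary.** *Let $X$ have a uniformizing local system and a basic point.*

i) *If $\mathcal{D}$ has no factor of dimension one, then $X_{\overline K}$ can be defined over a number field.*

ii) *If $\mathcal{D}$ has no factor of rank one, then $X_{\mathbb{C}}$ and a connected Shimura variety have a common finite étale cover.*

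*Proof.* By theorem 6.3, $X(\mathbb{C})$ is the quotient of $\mathcal{D}$ by a co-compact lattice. In case (i) such a quotient has no deformations [CV], so it is defined over $\overline{\mathbb{Q}}$. In case (ii) the lattice is arithmetic [Ma].
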